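\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Asymptotic Surjectivity of the Group Counting Function]
{On the Asymptotic Surjectivity of the Group Counting Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(n)$ be the number of groups of order $n$, up to isomorphism. A well-known conjecture says that $f$ takes every positive integer value. The evidence for it consists of computations and of formulas for special orders. We prove that $f$ takes every sufficiently large value $N$, and that it does so at an order of the form $\ell^4m^3pqr$ which is bounded by a fixed power of $N$. The proof has a step resembling the second-moment method by which de Launey, following Erd\H{o}s and Odlyzko, passed from the Paley orders to a set of positive density. The new ingredient is a family of orders at which the number of groups is a linear function of three independent primes.
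\end{abstract}

\keywords{Enumeration of finite groups, group numbers, coprime action, second moment method, sums of primes.}

\maketitle

\section{Overview}

Call $N$ a \emph{group number} if $N=f(n)$ for some $n$. The conjecture that every positive integer is a group number is discussed by Blackburn, Neumann and Venkataraman \cite{BNV} and by Conway, Dietrich and O'Brien \cite{CDO}. As reported in the latter paper, Dennis has checked it up to $10^7$. Infinite families of group numbers come from H\"older's formula for squarefree orders \cite{Hol}, and from formulas for orders with few prime factors \cite{DEP,EM,Wes}. For example, $p+2$ and $(p+9)/2$ are group numbers for every odd prime $p$. We know of no earlier proof that the group numbers have positive density. We shall show that the conjecture has at most finitely many exceptions.

\begin{theorem}\label{MainThm}
There are constants $N_0$ and $c_1$ with the following property. For every integer $N\geq N_0$, there are distinct odd primes $\ell,m,p,q,r$ such that $n=\ell^4m^3pqr$ satisfies $f(n)=N$ and $n\leq N^{c_1}$.
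\end{theorem}

The arithmetic part of the proof resembles de Launey's work on Hadamard matrices \cite{deL}, which uses an argument of Erd\H{o}s and Odlyzko \cite{EO}. Suppose that an algebraic construction reaches only shifted primes. One gives it a further free parameter, and counts, for each target integer, the values of the parameter which lead to a prime. The mean of this count is found from the distribution of primes in progressions, and a second moment shows that the count is often positive.

For groups, put
\begin{align*}
F_1(p,q,r)&=187+2(p-1)+\frac{q-1}{3}+(r-1),\\
F_2(p,q,r)&=188+2(p-1)+\frac{q-1}{3}+\frac{r-1}{6}.
\end{align*}
We say that $(p,q,r)$ is \emph{admissible} if $p,q,r$ are primes with
\[
p\equiv1\ (\mathrm{mod}\ 4),\quad q\equiv1\ (\mathrm{mod}\ 6),\quad r\equiv1\ (\mathrm{mod}\ 12),\quad p<q<r<2p.
\]
The arithmetic half of the proof is the next theorem.

\begin{theorem}\label{NumberThm}
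Every sufficiently large odd integer is the value of $F_1$ at an admissible triple. Every sufficiently large even integer is the value of $F_2$ at an admissible triple.
\end{theorem}

The algebraic half is an exact count.

\begin{lemma}\label{GroupLemma}
Let $(p,q,r)$ be admissible, and let $m>pqr$ and $\ell>m^3$ be primes. Suppose that $\ell$ is a primitive root modulo $m$, and that its multiplicative orders modulo $p,q,r$ are $2,3,4$ respectively. Then
\[
f(\ell^4m^3pqr)=
\begin{cases}
F_1(p,q,r)&\text{if $m$ has orders $4,3,2$ modulo $p,q,r$,}\\
F_2(p,q,r)&\text{if $m$ has orders $4,2,3$ modulo $p,q,r$.}
\end{cases}
\]
\end{lemma}

These two statements give Theorem~\ref{MainThm}. Given a large $N$, take the triple supplied by Theorem~\ref{NumberThm}, and put $v=pqr$, so that $v\ll N^3$. Residues of the required orders exist modulo $p$, $q$ and $r$. Linnik's theorem \cite[Chapter 18]{IK} states that every reduced class modulo $d\geq2$ contains a prime not exceeding $d^{c}$, for an absolute constant $c$. Use it to choose $m$ with the required orders and with $m\equiv1\pmod{2^i}$, where $v<2^i\leq2v$. Use it again to choose $\ell$ in the required class modulo $vm$ and with $\ell\equiv1\pmod{2^j}$, where $m^3<2^j\leq2m^3$. Then $m>v$ and $\ell>m^3$, and both primes are bounded by a fixed power of $N$. Lemma~\ref{GroupLemma} now gives $f(\ell^4m^3v)=N$.

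\begin{remark}
1. We do not prove the conjecture in full. Our use of the Siegel--Walfisz theorem yields no value for $N_0$, so a finite range beyond the computations remains undecided.\newline
2. The contributions of different primes to $f(n)$ are usually multiplied together, as in H\"older's formula. In Lemma~\ref{GroupLemma} they are added. Each of $p,q,r$ can act on the Sylow subgroups of orders $\ell^4$ and $m^3$ in many inequivalent ways, but when one of them uses this freedom, the other two have only boundedly many ways left.
\end{remark}

It may help to see why three primes are used. In \cite{deL} the free parameter is a power of two, and the closest analogue for groups is the following result.

\begin{proposition}\label{Prop}
For every odd prime $p$ and every $j\geq0$, there is a cubefree $n$ with $f(n)=2^{j+1}+(p+5)/2$. The integers of this form have positive lower density, but they omit an infinite arithmetic progression.
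\end{proposition}

The omitted progression comes from covering congruences, and plays the part that the Riesel numbers play in \cite{deL}. In our construction, the free parameter is a second prime. There are then so many choices that the second moment can be estimated about the mean, and the targets which are missed turn out to be sparser than the primes. A third prime moves any given large $N$ off this sparse set.

Section~\ref{TheoremSection} contains the moment calculations which prove Theorem~\ref{NumberThm}. Section~\ref{PropSection} sets up the counting of groups and applies it to Proposition~\ref{Prop}. Section~\ref{LemmaSection} applies it to Lemma~\ref{GroupLemma}.

\section{Proof of Theorem 1.2}\label{TheoremSection}

The method of this section is classical. The variance argument is the one used by Chudakov, van der Corput and Estermann for Goldbach's problem (see \cite[Chapter 3]{Vau}), and the approximation to the primes is that of Heath-Brown \cite{HB}. We give the details for our coefficients. Throughout, $x$ is large, and $\mathcal K$ is the set of integers $k\equiv1\pmod6$ with $7.3x\leq k\leq7.6x$.

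\begin{lemma}\label{BinaryLemma}
All but $O(x/\log^2x)$ of the integers $k\in\mathcal K$ can be written as $6p+q$, where $p$ and $q$ are primes with
\[
p\equiv1\ (\mathrm{mod}\ 4),\qquad x<p\leq1.01x,\qquad1.2x<q\leq1.6x.
\]
\end{lemma}

Let us first derive Theorem~\ref{NumberThm} from this. The equations $N=F_1(p,q,r)$ and $N=F_2(p,q,r)$ say that $6p+q=k_r$, where, respectively,
\[
k_r=3N-551-3r\qquad\text{and}\qquad k_r=\tfrac12(6N-1113-r).
\]
For odd $N$, use the first expression, and define $x$ by $13.2x=3N-551$. For even $N$, use the second, and define $x$ by $16.9x=6N-1113$. Let $r$ run over the primes congruent to $1$ modulo $12$ in $(1.9x,1.91x]$. In both cases, $k_r\equiv1\pmod6$ and $7.47x\leq k_r\leq7.5x$, so $k_r\in\mathcal K$.

There are $\gg x/\log x$ such primes $r$, and they give distinct integers $k_r$. Hence, for large $N$, some $k_r$ equals $6p+q$ as in the lemma. Then $q\equiv k_r\equiv1\pmod6$ and $p<q<r<2p$, so the triple is admissible, and the theorem follows.

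We turn to Lemma~\ref{BinaryLemma}. Write $e(\alpha)=e^{2\pi i\alpha}$, and let $\theta(n)$ be $\log n$ if $n$ is prime and $0$ otherwise. Two standard estimates are needed. The Siegel--Walfisz theorem \cite[Chapter 5]{IK} states that, for each fixed $A$ and uniformly for $(a,d)=1$,
\begin{equation}\label{SW}
\sum_{n\leq y,\ n\equiv a\,(\mathrm{mod}\,d)}\theta(n)=\frac{y}{\phi(d)}+O\Bigl(\frac{y}{\log^Ay}\Bigr).
\end{equation}
Vinogradov's estimate \cite[Theorem 3.1]{Vau} states that, if $(h,d)=1$, $d\leq y$ and $|\alpha-h/d|\leq d^{-2}$, then
\begin{equation}\label{Vin}
\sum_{n\leq y}\theta(n)e(n\alpha)\ll\bigl(yd^{-1/2}+y^{4/5}+y^{1/2}d^{1/2}\bigr)\log^4y.
\end{equation}

Put $Q=\log^{12}x$, and define
\[
\theta_Q(n)=\sum_{d\leq Q}\frac{\mu(d)}{\phi(d)}R_d(n),\qquad\text{where}\quad
R_d(n)=\sum_{\substack{h\bmod d\\(h,d)=1}}e(-hn/d).
\]
Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ in $(x,1.01x]$, and let $J$ be the set of integers in $(1.2x,1.6x]$. For any integer $k$, put
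\[
S(k,x)=\sum_{\substack{p\in\mathcal P\\k-6p\in J}}\theta(k-6p)\log p,\qquad
T(k,x)=\sum_{\substack{p\in\mathcal P\\k-6p\in J}}\theta_Q(k-6p)\log p.
\]
Thus $S(k,x)$ is a weighted count of the representations of $k$, and $T(k,x)$ serves as its mean.

\begin{lemma}\label{MeanLemma}
We have $T(k,x)\geq x/200$ for all but $O(x/\log^2x)$ of the integers $k\in\mathcal K$.
\end{lemma}

\begin{proof}
For $k\in\mathcal K$, the condition $k-6p\in J$ holds for every $p\in\mathcal P$. For squarefree $d$, we have $R_d=\prod_{s\mid d}R_s$, where $s$ runs over primes. Here $R_s(n)=s-1$ if $s\mid n$, and $R_s(n)=-1$ otherwise. So $R_s(k-6p)=-1$ for $s=2,3$. For $s\geq5$, the average of $R_s(k-6p)$ over the nonzero residues $p$ modulo $s$ is $-1$ if $s\mid k$, and $1/(s-1)$ otherwise.

Let $\gamma$ be the multiplicative function, supported on squarefree integers, with
\[
\gamma(s)=\frac1{s-1}\quad\text{if }s\mid6k,\qquad\gamma(s)=-\frac1{(s-1)^2}\quad\text{if }s\nmid6k.
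\]
For each squarefree $d\leq Q$, split $\mathcal P$ into classes modulo $4d/(d,6)$, and apply \eqref{SW} with $A=36$. This gives
\[
T(k,x)=\frac{x}{200}\sum_{d\leq Q}\gamma(d)+O(x/Q).
\]
The complete sum satisfies
\[
\sum_{d\geq1}\gamma(d)=\prod_s(1+\gamma(s))\geq3\prod_{n\geq4}(1-n^{-2})=\frac94.
\]
Writing $\tau$ for the divisor function, its tail satisfies
\[
\sum_{d>Q}|\gamma(d)|\leq Q^{-1/2}\prod_s\bigl(1+s^{1/2}|\gamma(s)|\bigr)\ll\frac{\tau(k)}{\log^6x}.
\]
Since $\sum_{k\leq8x}\tau(k)\ll x\log x$, we have $\tau(k)\leq\log^3x$ with $O(x/\log^2x)$ exceptions. For every other $k$, the required bound holds.
\end{proof}

\begin{lemma}\label{VarLemma}
We have $\sum_k\bigl(S(k,x)-T(k,x)\bigr)^2\ll x^3/\log^3x$.
\end{lemma}

\begin{proof}
Let $G$, $G_Q$ and $V$ be the sums of $\theta(n)e(n\alpha)$, $\theta_Q(n)e(n\alpha)$ and $e(n\alpha)$ over $n\in J$. By Parseval's identity, the sum in the lemma equals
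\[
\int_0^1\Bigl|\sum_{p\in\mathcal P}e(6p\alpha)\log p\Bigr|^2|G(\alpha)-G_Q(\alpha)|^2\,d\alpha
\ \ll\ x\log x\,\sup_\alpha|G(\alpha)-G_Q(\alpha)|^2.
\]
It is therefore enough to show that $G-G_Q\ll x/\log^2x$. We have
\begin{equation}\label{GQ}
G_Q(\alpha)=\sum_{d'\leq Q}\frac{\mu(d')}{\phi(d')}\sum_{\substack{h'\bmod d'\\(h',d')=1}}V(\alpha-h'/d'),
\end{equation}
and $V(\beta)\ll1/\|\beta\|$, where $\|\beta\|$ is the distance from $\beta$ to the nearest integer. By Dirichlet's approximation theorem, $\alpha=h/d+\beta$, with $(h,d)=1$, $d\leq x/Q^3$ and $|\beta|\leq Q^3/(dx)$.

Suppose that $d\leq Q$. Then \eqref{SW} and partial summation give
\[
G(\alpha)=\frac{\mu(d)}{\phi(d)}V(\beta)+O(x/Q).
\]
The main term is the term of \eqref{GQ} belonging to $h/d$. Every other term has $\|\alpha-h'/d'\|\geq1/(2Q^2)$, so these terms contribute $O(Q^3)$ in all.

Suppose that $d>Q$. Then \eqref{Vin} gives $G(\alpha)\ll xQ^{-1/2}\log^4x=x/\log^2x$. Every term of \eqref{GQ} has
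\[
\|\alpha-h'/d'\|\geq\frac1{dQ}-|\beta|\geq\frac1{2dQ}\geq\frac{Q^2}{2x},
\]
so $G_Q(\alpha)\ll x/Q$. In both cases we obtain the required bound.
\end{proof}

If $k\in\mathcal K$ has no representation, then $S(k,x)=0$. Either $k$ is one of the exceptions in Lemma~\ref{MeanLemma}, or it contributes at least $(x/200)^2$ to the sum in Lemma~\ref{VarLemma}. There are $O(x/\log^2x)$ integers of the first kind and $O(x/\log^3x)$ of the second. This proves Lemma~\ref{BinaryLemma}, and with it Theorem~\ref{NumberThm}.

\section{Proof of the Proposition}\label{PropSection}

The standard facts about finite groups used from here on can be found in \cite{Hup}. Let $C$ be a cyclic group of order $v$, and let $\Gamma=\Aut(C)=(\Z/v\Z)^*$. A \emph{$C$-group} is a group $U$ together with a homomorphism $C\to\Aut(U)$. An isomorphism of $C$-groups is required to respect the action. By composition, $\Gamma$ permutes the isomorphism classes of $C$-groups of any given order. The following lemma is a case of a principle due to Taunt \cite{Tau}.

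\begin{lemma}\label{CountLemma}
Suppose that $(u,v)=1$ and $(uv,\phi(v))=1$. Then $f(uv)$ is the number of orbits of $\Gamma$ on the isomorphism classes of $C$-groups of order $u$.
\end{lemma}

\begin{proof}
The hypothesis forces $v$ to be squarefree. Let $G$ have order $uv$, and let $s$ be a prime dividing $v$. Since $s-1$ is prime to $|G|$, a Sylow $s$-subgroup is central in its normalizer. By Burnside's transfer theorem, $G$ has a normal subgroup of index $s$. The intersection $U$ of these subgroups has order $u$, and $G/U$ is cyclic. By the Schur--Zassenhaus theorem, $G=U\rtimes C$, and all complements to $U$ are conjugate.

An isomorphism $U\rtimes C\to U'\rtimes C$ carries $U$ to $U'$, since these are normal Hall subgroups. After composition with an inner automorphism, it also carries $C$ to $C$. So the two semidirect products are isomorphic exactly when $U$ and $U'$ become isomorphic as $C$-groups after one action is composed with an element of $\Gamma$.
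\end{proof}

Let $\ell$ be a prime not dividing $v$. An elementary abelian $C$-group of order $\ell^d$ is a $d$-dimensional module for $C$ over $\F_\ell$, and so is a direct sum of irreducible modules. The irreducible modules correspond to the orbits of multiplication by $\ell$ on $\Z/v\Z$, and the dimension of a module is the length of its orbit. We call any member of the orbit a \emph{label} of the module. The group $\Gamma$ acts on labels by multiplication.

We now prove Proposition~\ref{Prop}. By Dirichlet's theorem, choose primes $p<r_1<\dots<r_j$, with each $r_i$ congruent to $-1$ modulo all the earlier primes in the list. Put $v=pr_1\cdots r_j$. Choose a prime $\ell>v$ which is $1$ modulo $p$ and $-1$ modulo each $r_i$. Lemma~\ref{CountLemma} applies with $u=\ell^2$, and the orbits are as follows.

The cyclic group of order $\ell^2$ gives $2$ orbits, according as the subgroup of $C$ of order $p$ acts trivially or not. A sum of two $1$-dimensional modules is described by an unordered pair of labels in $\F_p$. The zero pair gives one orbit. The other pairs give one orbit for each orbit of $t\mapsto t^{-1}$ on $\F_p\cup\{\infty\}$, and there are $(p+3)/2$ of these. An irreducible $2$-dimensional module has a label whose additive order is divisible by some $r_i$. There is one orbit for each such order, making $2(2^j-1)$. Therefore
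\[
f(\ell^2v)=2+1+\frac{p+3}{2}+2(2^j-1)=2^{j+1}+\frac{p+5}{2}.
\]

An integer $N$ has this form exactly when $2N-5=p+2^{j+2}$. Romanoff \cite{Rom} proved, by the second-moment argument which also underlies \cite{EO} and \cite{deL}, that the integers $p+2^i$ have positive lower density. Those with $p=2$ or $i<2$ have density zero, so the integers $N$ also have positive lower density. Erd\H{o}s \cite{Erd} found an infinite progression of odd integers containing no number $p+2^i$. This gives the last assertion.

\section{Proof of Lemma 1.3}\label{LemmaSection}

Put $v=pqr$ and $u=\ell^4m^3$. If an odd prime $s$ divides $t-1$, where $t$ is an odd prime, then $t>2s$. Since $p<q<r<2p$ and $\ell,m>v$, the hypotheses of Lemma~\ref{CountLemma} hold. We have $\Gamma=\F_p^*\times\F_q^*\times\F_r^*$, and we write labels as triples in $\F_p\times\F_q\times\F_r$.

None of $m,m^2,m^3$ is $1$ modulo $\ell$, and none of $\ell,\dots,\ell^4$ is $1$ modulo $m$. By Sylow's theorem, a group of order $u$ is therefore the direct product of its two Sylow subgroups. So we must count the orbits of $\Gamma$ on $\mathcal X\times\mathcal Y$, where $\mathcal X$ and $\mathcal Y$ are the sets of isomorphism classes of $C$-groups of orders $\ell^4$ and $m^3$.

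For a prime $s$ and a divisor $i$ of $s-1$, let $\Omega_s(i)$ be the quotient of $\F_s^*$ by its subgroup of order $i$. When $s\in\{q,r\}$, we let $\Gamma$ act on this set through its factor $\F_s^*$. The next two lemmas describe $\mathcal Y$ and $\mathcal X$. They agree with the counts of groups of orders $m^3s$ and $\ell^4s$ in \cite{Wes} and \cite{EM}, but we need the action of $\Gamma$ as well, so we prove them directly.

We shall use the following facts. Let $P$ be a $C$-group of order a power of $w$, where $w$ is $\ell$ or $m$. Let $\Phi$ be its Frattini subgroup, and put $V=P/\Phi$. The kernel of $\Aut(P)\to\GL(V)$ is a $w$-group, so $C$ acts on $P$ and on $V$ with the same kernel. Since $v$ is prime to $w(w-1)$, the group $C$ acts trivially on any group of order $w$. In particular, the action on $P$ is trivial if $\dim V=1$.

If $|\Phi|=w$, then $\Phi$ is central, and we identify it with $\F_w$. Commutators then define an alternating form $\omega$ on $V$. Since $w$ is odd, the map $g\mapsto g^w$ defines a linear form $\lambda$ on $V$. Both forms are invariant under $C$, and they are not both zero.

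Finally, $H_w$ denotes the nonabelian group of order $w^3$ and exponent $w$. The map $\Aut(H_w)\to\GL_2(w)$ is onto, and an automorphism acts on the centre by its determinant.

\begin{lemma}\label{YLemma}
Write $\{q,r\}=\{s,t\}$, where $m$ has order $3$ modulo $s$ and order $2$ modulo $t$. Then $\mathcal Y$ consists of five fixed points, one copy of $\Omega_s(3)$, and two copies of $\Omega_t(2)$. In particular, $\F_p^*$ acts trivially on $\mathcal Y$.
\end{lemma}

\begin{proof}
The five groups of order $m^3$, with trivial action, give the fixed points. A label with nonzero $p$-component has an orbit of length at least $4$. A label whose other two components are both nonzero has an orbit of length at least $6$. So the nontrivial irreducible modules of dimension at most $3$ are those of dimension $3$, indexed by $\Omega_s(3)$, and those of dimension $2$, indexed by $\Omega_t(2)$. The elementary abelian group of order $m^3$ therefore contributes one copy of each set.

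In any other $C$-group $P$ with nontrivial action, $V$ is irreducible of dimension $2$, and $|\Phi|=m$. The kernel of $\lambda$ is a nonzero submodule, so $\lambda=0$ and $P\cong H_m$. By the Schur--Zassenhaus theorem, every homomorphism $C\to\GL_2(m)$ lifts to $\Aut(H_m)$, and any two lifts are conjugate. The nontrivial actions on $H_m$ are thus classified by the modules $V$. They give the second copy of $\Omega_t(2)$.
\end{proof}

\begin{lemma}\label{XLemma}
Let $\mathcal X'$ be the set of orbits of $\F_p^*$ on $\mathcal X$. Under the action of $\F_q^*\times\F_r^*$, it consists of $(p+83)/4$ fixed points, one copy of $\Omega_q(3)$, and two copies of $\Omega_r(4)$.
\end{lemma}

\begin{proof}
There are $15$ groups of order $\ell^4$. With trivial action, they give $15$ fixed points. From now on, let $P$ be a $C$-group of order $\ell^4$ with nontrivial action. The nontrivial irreducible modules of dimension at most $4$ are:
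\begin{itemize}
\item those with labels $(a,0,0)$, $a\neq0$, of dimension $2$;
\item those with labels $(0,b,0)$, $b\neq0$, of dimension $3$;
\item those with labels $(a,0,c)$, $c\neq0$, of dimension $4$.
\end{itemize}

\emph{Case 1: $\dim V=4$.} Here $P=V$. If $V$ is irreducible, then up to the action of $\F_p^*$ it is determined by whether $a=0$, together with the class of $c$ in $\Omega_r(4)$. This gives two copies of $\Omega_r(4)$. If $V$ has a $3$-dimensional irreducible summand, then the other summand is trivial. This gives one copy of $\Omega_q(3)$.

Otherwise $V$ is described by an unordered pair $a,a'\in\F_p$, each defined up to sign and not both zero. Here a zero stands for two trivial summands. Up to the action of $\F_p^*$, these modules correspond to the orbits of the four maps $z\mapsto\pm z^{\pm1}$ on $\F_p\cup\{\infty\}$. Since $p\equiv1\pmod4$, there are three orbits of size two, namely $\{0,\infty\}$, $\{\pm1\}$ and $\{\pm\sqrt{-1}\}$. The other $p-5$ points lie in orbits of size four. We obtain $(p+7)/4$ fixed points of $\mathcal X'$.

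\emph{Case 2: $\dim V=3$.} Here $|\Phi|=\ell$. If $\omega\neq0$, its radical is an invariant line. If $\lambda\neq0$, its kernel is an invariant plane. So $V$ is reducible, and $V=V_2\oplus V_1$, where $V_2$ is irreducible of dimension $2$ and $V_1$ is trivial. These summands are the only proper nonzero submodules. Hence $\lambda$ vanishes on $V_2$, and $V_1$ lies in the radical of $\omega$.

The preimage of $V_2$ in $P$ therefore has order $\ell^3$ and exponent $\ell$, and is abelian exactly when $\omega=0$. The preimage of $V_1$ is central of order $\ell^2$, and is cyclic exactly when $\lambda\neq0$. Writing $Z_n$ for the cyclic group of order $n$, we find that $P$ is one of
\[
Z_{\ell^2}\times Z_\ell\times Z_\ell,\qquad H_\ell\times Z_\ell,\qquad H_\ell\circ Z_{\ell^2},
\]
the last being the central product. Each has an automorphism of order $p$, because $p$ divides $|\mathrm{SL}_2(\ell)|$.

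\emph{Case 3: $\dim V=2$.} Here $V$ is irreducible, so $P$ has no characteristic subgroup of index $\ell$. The two cyclic factors of $P/P'$ must then have equal orders. Otherwise the elements of $P/P'$ of less than maximal order would give such a subgroup. Thus either $P\cong Z_{\ell^2}\times Z_{\ell^2}$, or $P/P'\cong Z_\ell\times Z_\ell$ and $|P'|=\ell^2$.

Suppose the latter holds, and let $g,h$ generate $P$. If $P'$ were central, it would be generated by $[g,h]$, and $[g,h]^\ell=[g^\ell,h]=1$, a contradiction. So $P$ induces a nontrivial $\ell$-group of automorphisms of $P'$. This group has order $\ell$, since $|P'|=\ell^2$. The centralizer of $P'$ is then a characteristic subgroup of index $\ell$, which is impossible. Hence $P\cong Z_{\ell^2}\times Z_{\ell^2}$. This group does have an automorphism of order $p$, since its automorphism group maps onto $\GL_2(\ell)$.

Cases 2 and 3 have produced four groups $P$, and in each of them $C$ acts through its quotient of order $p$. A Sylow $p$-subgroup of $\Aut(P)$ embeds in $\GL_3(\ell)$, whose Sylow $p$-subgroups lie in copies of $\F_{\ell^2}^*$ and so are cyclic. All subgroups of order $p$ in $\Aut(P)$ are therefore conjugate. Consequently, each of the four groups gives exactly one point of $\mathcal X'$, and this point is fixed. The total number of fixed points is $15+(p+7)/4+4=(p+83)/4$.
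\end{proof}

Since $\F_p^*$ acts trivially on $\mathcal Y$, the number $f(uv)$ equals the number of orbits of $\F_q^*\times\F_r^*$ on $\mathcal X'\times\mathcal Y$. The product of a fixed point with an orbit is a single orbit, and so is $\Omega_q(i)\times\Omega_r(j)$. On the other hand, for $s\in\{q,r\}$, the set $\Omega_s(i)\times\Omega_s(j)$ splits into $(s-1)/\mathrm{lcm}(i,j)$ orbits.

The set $\mathcal Y$ has eight orbits. We take in turn the fixed points of $\mathcal X'$, its copy of $\Omega_q(3)$, and its two copies of $\Omega_r(4)$. If $m$ has order $3$ modulo $q$ and order $2$ modulo $r$, we obtain
\[
f(uv)=8\cdot\frac{p+83}{4}+\Bigl(5+\frac{q-1}{3}+2\Bigr)+2\Bigl(5+1+2\cdot\frac{r-1}{4}\Bigr),
\]
which is $F_1(p,q,r)$. If $m$ has order $2$ modulo $q$ and order $3$ modulo $r$, we obtain
\[
f(uv)=8\cdot\frac{p+83}{4}+\Bigl(5+1+2\cdot\frac{q-1}{6}\Bigr)+2\Bigl(5+\frac{r-1}{12}+2\Bigr),
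\]
which is $F_2(p,q,r)$. Lemma~\ref{GroupLemma} is proved.

\end{document}
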